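\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aa}{\mathfrak{A}}
\newcommand{\Qh}{\widehat{Q}}
\newcommand{\Lh}{\widehat{\Lambda}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Ideals of crossed products and $C^*$-superrigidity]
{Ideals of crossed products and $C^*$-superrigidity, with applications to lamplighter and Baumslag--Solitar groups}
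\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A discrete group is $C^*$-superrigid if no other group has the same reduced $C^*$-algebra. We prove that there are amenable $C^*$-superrigid groups with infinite conjugacy classes, which settles a problem recorded by Ariza Mej\'ia, Chifan and Fern\'andez Quero. The lamplighter groups $(\Z/m\Z)\wr\Z^d$ with $m$ squarefree are examples, and so are the solvable Baumslag--Solitar groups $BS(1,n)$ with $|n|\ge2$ and certain lattices in $\mathrm{Sol}$. The proof recovers an unknown group from the ideals of a crossed product by an expansive action.
\end{abstract}

\maketitle

\section{Introduction}

The question of how much a group $C^*$-algebra remembers about its group goes back at least to Scheinberg, who showed in 1974 that a torsion-free abelian group is determined by the topology of its dual \cite{Scheinberg}. A discrete group $G$ is now called \emph{$C^*$-superrigid} if $C^*_r(H)\cong C^*_r(G)$ implies $H\cong G$ for every discrete group $H$. Nonamenable examples were found by Chifan and Ioana \cite{CI}. The amenable examples beyond Scheinberg's include certain Bieberbach groups (work of Knudby, Raum, Thiel and White, described in \cite{ER}), the finitely generated torsion-free two-step nilpotent groups of Eckhardt and Raum \cite{ER}, and the free nilpotent groups of Omland \cite{Omland}.

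All of these amenable groups are virtually nilpotent, and so each has nontrivial finite conjugacy classes. At the opposite extreme are the \emph{icc} groups, the infinite groups whose nontrivial conjugacy classes are all infinite. By Connes' theorem \cite{Connes}, all countable amenable icc groups have the same von Neumann algebra, and their $C^*$-algebras have trivial centre. In February 2026, Ariza Mej\'ia, Chifan and Fern\'andez Quero noted that it was not known whether any amenable icc group is $C^*$-superrigid \cite{ACF}. The $K$-theory of the most familiar candidates has been computed \cite{FPV, Li, PoV}, but $K$-theory alone says little about an unknown group $H$, which could have torsion and need not be finitely generated.

Here we show that such groups exist. For a nontrivial finite abelian group $F$ and $d\geq1$, the lamplighter group $F\wr\Z^d$ is $C^*$-superrigid exactly when $|F|$ is squarefree (Theorem~\ref{thm:lamp}). We also obtain finitely presented torsion-free examples, among them the groups $BS(1,n)$ with $|n|\ge2$ and the polycyclic group associated to Arnold's cat map (Corollary~\ref{cor:pid}).

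We organise our argument by analogy with the description of the ideals of a Steinberg algebra by Clark, Edie-Michell, an Huef and Sims \cite{CEHS}. They separate the ideal structure into two layers. The \emph{basic} ideals correspond to the open invariant subsets of the unit space \cite[Theorem~3.1]{CEHS}, and a general ideal is specified point by point, by attaching an ideal of the coefficient ring to each unit \cite[Theorem~5.4]{CEHS}. The algebras of our groups are crossed products $C(X)\rtimes\Z^d$. The actions have periodic points, so they are not strongly effective and the theorems of \cite{CEHS} do not apply as stated. But both layers are still present, with the group algebra of the stabiliser of a point playing the part of the coefficient ring. Each layer yields a different piece of information about a group $H$ with $C^*(H)\cong C(X)\rtimes\Z^d$.

Section~\ref{sec:basic} deals with the basic ideals. When the action is expansive, the ideal attached to the complement of the fixed points is a compact element of the ideal lattice. This forces a finiteness condition on $H$.

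In Section~\ref{sec:nonbasic} we turn to the nonbasic ideals which lie over a finite orbit. They are parameterised by a torus, and $H$ supplies a torus action on this parameter space. We compute the stabilisers of that action from winding numbers of determinants, and deduce that $H$ is an extension of $\Z^d$ by a finitely generated module whose dual has the same numbers of periodic points as $X$. At no stage do we need the isomorphism to respect the subalgebra $C(X)$. The argument does need the winding numbers to be consistent from one orbit to the next, and Section~\ref{sec:winding} verifies this for two classes of actions.

What remains is commutative algebra, and we carry it out in Section~\ref{sec:apps}. There we prove the superrigidity theorems and work through two examples.

\section{Preliminaries}\label{sec:prelims}

Ideals of $C^*$-algebras are closed and two-sided. For a discrete group $H$ we write $C^*(H)$ for the full group $C^*$-algebra, and we identify its representations with the unitary representations of $H$. If $M$ is a normal subgroup of $H$, then the kernel $J_M$ of $C^*(H)\to C^*(H/M)$ is the ideal generated by $\{h-1:h\in M\}$, and $M=\{h\in H:h-1\in J_M\}$.

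If $C^*_r(H)$ has a character, then $H$ is amenable and $C^*_r(H)=C^*(H)$ \cite[Theorem~2.6.8]{BO}. So to prove that an amenable group $G$ is $C^*$-superrigid, it suffices to show that $C^*(H)\cong C^*(G)$ implies $H\cong G$. It is this stronger statement that we prove.

For a compact connected abelian group $K$, every continuous map $K\to\T$ is homotopic to exactly one character. This is a theorem of van Kampen; see \cite[Chapter~8]{HM}. We use it to identify the group of homotopy classes of such maps with $\widehat K$.

Throughout, $Q=\Z^d$ for some $d\ge1$. For a subgroup $\Lambda$ of $Q$, we write $\Lambda^\perp$ for its annihilator in $\Qh$. Let $Q$ act on a compact metric space $(X,\operatorname{dist})$. The set of points fixed by $\Lambda$ is denoted $X^\Lambda$. The action is \emph{expansive} if there exists $c>0$ such that whenever $x\ne y$ we have $\operatorname{dist}(qx,qy)\ge c$ for some $q\in Q$. In that case a compactness argument shows that $X^\Lambda$ is finite for each $\Lambda$ of finite index. Since a subgroup of index $n$ contains $nQ$, there are then only finitely many orbits with $n$ points.

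We write $\Aa:=C(X)\rtimes Q$, and $u_q$ for the canonical unitaries; see \cite{Williams} for background. For an open invariant set $U\subseteq X$, the ideal generated by $C_0(U)$ is
\[
I_U:=C_0(U)\rtimes Q,\quad\text{and}\quad \Aa/I_U\cong C(X\setminus U)\rtimes Q.
\]
Borrowing the term from \cite{CEHS}, we call the ideals $I_U$ \emph{basic}.

Let $O$ be an orbit with $n$ points and stabiliser $\Lambda$. Choose $x\in O$ and representatives $q_1,\dots,q_n$ for $Q/\Lambda$. The elements $u_{q_i}1_{\{x\}}u_{q_j}^*$ are matrix units in $C(O)\rtimes Q$, and they give an isomorphism
\begin{equation}\label{eq:orbit}
\Aa/I_{X\setminus O}\cong M_n(C^*(\Lambda))\cong C(\Lh,M_n).
\end{equation}
So the ideals containing $I_{X\setminus O}$ correspond to the ideals of the coefficient algebra $C^*(\Lambda)$. For $z\in\Lh$, let $\pi_{O,z}:\Aa\to M_n$ be evaluation at $z$. The following facts are standard.

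\begin{lemma}\label{lem:irreps}
Let $Q$ act on a compact metric space $X$.
\begin{enumerate}
\item\label{it:irr1} Each finite-dimensional irreducible representation of $\Aa$ is equivalent to exactly one $\pi_{O,z}$.
\item\label{it:irr2} If the union of the finite orbits is dense, then the $\pi_{O,z}$ separate the points of $\Aa$.
\item\label{it:irr3} For $q\in Q$, the function $z\mapsto\det\pi_{O,z}(u_q)$ is a constant multiple of $z\mapsto z(|O|q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The restriction to $C(X)$ of a finite-dimensional irreducible representation is supported on a single finite orbit, so \eqref{it:irr1} follows from \eqref{eq:orbit}.

The common kernel of the $\pi_{O,z}$ is an intersection of basic ideals, and so it is invariant under the dual action of $\Qh$. If it were nonzero, averaging a positive element would give a nonzero function in $C(X)$ that vanishes on every finite orbit. This gives \eqref{it:irr2}.

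The representation $q\mapsto\pi_{O,z}(u_q)$ is induced from $z$. It is therefore the sum of the characters $\chi\eta$, where $\chi$ is one extension of $z$ to $Q$ and $\eta$ ranges over $\Lambda^\perp$. Its determinant at $q$ is $z(|O|q)\prod_\eta\eta(q)$.
\end{proof}

Now let $A$ be a countable $\Z[Q]$-module and $X=\widehat A$. Then $C^*(A\rtimes Q)\cong C(X)\rtimes Q$. We write $A_\Lambda$ for the coinvariants, that is, the quotient of $A$ by the elements $\ell\cdot a-a$ with $\ell\in\Lambda$ and $a\in A$. Its dual is $X^\Lambda$. The ring $\Z[Q]$ is Noetherian and its maximal ideals have finite index, so Krull's intersection theorem shows that the finite quotient modules of a finitely generated module $A$ separate its points. Hence the points with finite orbit are dense in $\widehat A$.

\section{Basic ideals and finite generation}\label{sec:basic}

Finite generation of a group is not in general visible in its $C^*$-algebra: the groups $(\Z/2\Z)^{(\mathbb N)}$ and $\Z[1/2]/\Z$ have the same algebra, and nothing in it refers to generators. The goal of this section is a finiteness condition that can be detected in the lattice of ideals.

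\begin{thm}\label{thm:fg}
Let $Q$ act expansively on a compact metric space $X$, and let $H$ be a discrete group with $C^*(H)\cong C(X)\rtimes Q$. Then $[H,H]$ is the normal closure in $H$ of a finite set.
\end{thm}

An ideal is \emph{compact} if it belongs to every upward directed family of ideals whose union is dense in it. We prepare for the proof with two lemmas.

\begin{lemma}\label{lem:compact}
Let $U\subseteq X$ be open and invariant, and suppose that some compact $C\subseteq U$ meets every orbit in $U$. Then $I_U$ is compact.
\end{lemma}
\begin{proof}
Choose $f,g\in C_c(U)$ with values in $[0,1]$ such that $f=1$ on $C$ and $g=1$ on $\supp f$. Let $\{J_i\}$ be a directed family of ideals whose union is dense in $I_U$. Then $\|g+J_i\|<1$ for some $i$. Since $f=fg^k$ for all $k$, we get $f\in J_i$. Now $J_i\cap C(X)=C_0(V)$ for an open invariant set $V$, and $V$ contains $C$. Hence $U\subseteq V$ and $J_i=I_U$.
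\end{proof}

\begin{lemma}\label{lem:commutator}
Suppose that the action is expansive. Then the intersection of the kernels of the characters of $\Aa$ is the basic ideal $I_{X\setminus X^Q}$, and this ideal is compact.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:irreps}\eqref{it:irr1}, every character factors through the quotient $C(X^Q)\rtimes Q$. This quotient is commutative, which proves the first assertion.

Let $e_1,\dots,e_d$ generate $Q$, let $c$ be an expansive constant, and put
\[
C:=\{y\in X:\operatorname{dist}(e_iy,y)\ge c\text{ for some }i\}.
\]
This is a compact subset of $X\setminus X^Q$. If $x\notin X^Q$, then $e_ix\ne x$ for some $i$. So there exists $q$ with $\operatorname{dist}(e_iqx,qx)\ge c$, and $qx\in C$. Lemma~\ref{lem:compact} now applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
In $C^*(H)$, the intersection of the kernels of the characters is $J_{[H,H]}$. By Lemma~\ref{lem:commutator} it is compact. As $M$ ranges over the normal closures of the finite subsets of $[H,H]$, the ideals $J_M$ form a directed family with dense union in $J_{[H,H]}$. So $J_M=J_{[H,H]}$ for one such $M$, and then $M=[H,H]$.
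\end{proof}

\section{Nonbasic ideals and the abelian kernel}\label{sec:nonbasic}

Let $O$ be a finite orbit with stabiliser $\Lambda$, and let $u\in\Aa$ be unitary. Then $z\mapsto\det\pi_{O,z}(u)$ is a continuous map from $\Lh$ to $\T$. We denote its homotopy class by
\[
w_O(u)\in\Lambda\subseteq Q.
\]
This depends only on the class of $u$ in $K_1(\Aa)$, and $w_O(uv)=w_O(u)+w_O(v)$. By Lemma~\ref{lem:irreps}\eqref{it:irr3},
\begin{equation}\label{eq:wq}
w_O(u_q)=|O|q.
\end{equation}

\begin{defn}
An action with at least one finite orbit has \emph{constant winding} if for each unitary $u\in\Aa$ there exists $w(u)\in Q$ such that $w_O(u)=|O|\,w(u)$ for every finite orbit $O$.
\end{defn}

Our main structural result is the following.

\begin{thm}\label{thm:main}
Let $Q$ act on a compact metric space $X$. Suppose that the action is expansive and has constant winding, and that the union of the finite orbits is dense. Let $H$ be a discrete group with $C^*(H)\cong C(X)\rtimes Q$. Then there is a surjective homomorphism $\varphi:H\to Q$ whose kernel $N$ is abelian, and
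\begin{enumerate}
\item\label{it:m1} $N$ is finitely generated as a $\Z[Q]$-module;
\item\label{it:m2} $|N_\Lambda|=|X^\Lambda|$ for every subgroup $\Lambda$ of finite index in $Q$; and
\item\label{it:m3} $[H,H]=[N,H]$.
\end{enumerate}
\end{thm}

The hypotheses of the theorem remain in force until the end of the section. We fix an isomorphism and identify $C^*(H)$ with $\Aa$. Each $h\in H$ is then a unitary in $\Aa$, and we define a homomorphism $\varphi:H\to Q$ by $\varphi(h):=w(h)$. Let $N:=\ker\varphi$. Our first lemma is a version of Scheinberg's argument \cite{Scheinberg}.

\begin{lemma}\label{lem:phi}
The homomorphism $\varphi$ is surjective, and $N/[H,H]$ is finite of order $|X^Q|$.
\end{lemma}
\begin{proof}
The character space of $\Aa$ is homeomorphic both to the compact group $\Hom(H,\T)$ and to $X^Q\times\Qh$. So $\Hom(H,\T)$ has $|X^Q|$ components, and its identity component $K$ corresponds to $\{x_0\}\times\Qh$ for some $x_0\in X^Q$. Passing to homotopy classes of maps into $\T$, this homeomorphism induces an isomorphism $\widehat K\cong Q$. It carries evaluation at $h\in H$ to $w_{\{x_0\}}(h)=\varphi(h)$. By Pontryagin duality every character of $K$ is evaluation at some $h$, so $\varphi$ is surjective. Moreover, $N/[H,H]$ is the annihilator of $K$, and hence is dual to $\Hom(H,\T)/K$.
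\end{proof}

Conjugation in $H$ induces an action of $Q$ on $\Hom(N,\T)$. The heart of the proof of Theorem~\ref{thm:main} is the next proposition.

\begin{prop}\label{prop:restrict}
Let $O$ be an orbit with $n$ points and stabiliser $\Lambda$. For each $z\in\Lh$, the restriction of $\pi_{O,z}$ to $N$ is a direct sum of $n$ distinct one-dimensional representations. These form a $Q$-orbit $O'$ in $\Hom(N,\T)$ with stabiliser $\Lambda$, and $O'$ does not depend on $z$.
\end{prop}

We need two lemmas about the continuous action $\gamma$ of $\Qh$ on $\Aa$ determined by
\[
\gamma_\chi(h)=\chi(\varphi(h))\,h\quad\text{for $h\in H$}.
\]
We stress that $\gamma$ need not be the dual action on the crossed product. The first lemma says that it nevertheless moves the primitive ideals over $O$ in a similar way. The second removes a possible projective obstruction, which can only arise when $d\ge2$. In both we write $\pi_z$ for $\pi_{O,z}$.

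\begin{lemma}\label{lem:torus}
There is a continuous action of $\Qh$ on $\Lh$ such that $\pi_z\circ\gamma_\chi$ is equivalent to $\pi_{\chi\cdot z}$. This action is transitive, and the stabiliser of each point is $\Lambda^\perp$.
\end{lemma}
\begin{proof}
The intersection of the kernels of the $n$-dimensional irreducible representations is invariant under every automorphism of $\Aa$. By \eqref{eq:orbit}, the quotient by this ideal is the direct sum of the algebras $C(\widehat{\Lambda_P},M_n)$, where $P$ ranges over the finitely many orbits with $n$ points and $\Lambda_P$ is the stabiliser of $P$. So $\gamma$ induces a continuous action on the disjoint union of the tori $\widehat{\Lambda_P}$. Since $\Qh$ is connected, each torus is invariant. This gives the action on $\Lh$.

Fix $z\in\Lh$, and define $\omega:\Qh\to\Lh$ by $\omega(\chi)=\chi\cdot z$. Pulling back homotopy classes of maps into $\T$ gives a homomorphism $\omega^*:\Lambda\to Q$. For $h\in H$ we have
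\[
\det\pi_{\omega(\chi)}(h)=\det\pi_z(\gamma_\chi(h))=\chi(n\varphi(h))\det\pi_z(h).
\]
As a function of $\chi$, the left-hand side has class $\omega^*(w_O(h))$ and the right-hand side has class $n\varphi(h)$. Constant winding gives $w_O(h)=n\varphi(h)$. Since $\varphi$ is surjective, $\omega^*(nq)=nq$ for all $q\in Q$. As $Q$ is torsion-free, it follows that $\omega^*$ is the inclusion of $\Lambda$ in $Q$.

Let $S$ be the stabiliser of $z$, and let $S^\perp\subseteq Q$ be its annihilator. The map $\omega$ factors through a continuous injection $\overline\omega:\Qh/S\to\Lh$. So the image $\Lambda$ of $\omega^*$ lies in $S^\perp$, and $S$ is finite. Thus $\overline\omega$ is a continuous injection between $d$-dimensional tori, and by invariance of domain it is a homeomorphism. Hence the action is transitive and the image of $\omega^*$ is all of $S^\perp$. That is, $S=\Lambda^\perp$.
\end{proof}

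\begin{lemma}\label{lem:commute}
Fix $z\in\Lh$. For $\eta\in\Lambda^\perp$, choose a unitary $W_\eta\in M_n$ such that $\pi_z(a)=W_\eta\pi_z(\gamma_\eta(a))W_\eta^*$ for all $a\in\Aa$. Then the $W_\eta$ commute with one another.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:torus} and Schur's lemma, for each $\chi\in\Qh$ there is a unique $V(\chi)\in PU(n)$ such that
\[
\pi_{\chi\cdot z}(a)=V(\chi)\,\pi_z(\gamma_\chi(a))\,V(\chi)^*\quad\text{for all }a\in\Aa.
\]
The map $y\mapsto\pi_y(a)$ is continuous on $\Lh$ by \eqref{eq:orbit}. So $V$ has closed graph, and it is continuous because $PU(n)$ is compact. For $\eta\in\Lambda^\perp$, the class of $W_\eta$ is $V(\eta)$. Also $(\chi\eta)\cdot z=\chi\cdot z$, and so uniqueness gives
\begin{equation}\label{eq:V}
V(\chi\eta)=V(\chi)V(\eta)\quad\text{for }\chi\in\Qh\text{ and }\eta\in\Lambda^\perp.
\end{equation}

Let $e:\R^d\to\Qh$ be the universal covering homomorphism. Lift $V\circ e$ to a continuous map $\widetilde V:\R^d\to SU(n)$ with $\widetilde V(0)=1$. Let $\ell\in e^{-1}(\Lambda^\perp)$. By \eqref{eq:V}, the maps $v\mapsto\widetilde V(v+\ell)$ and $v\mapsto\widetilde V(v)\widetilde V(\ell)$ lift the same map into $PU(n)$. They agree at $0$, so they are equal. Thus $\widetilde V$ restricts to a homomorphism on the abelian group $e^{-1}(\Lambda^\perp)$. Each $W_\eta$ is a scalar multiple of an element of the image of this homomorphism, and the result follows.
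\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:restrict}]
Let $D\subseteq M_n$ be the commutant of $\pi_z(N)$. Conjugation by $\pi_z(H)$ induces an action of $Q$ on $D$ which is unitary for the trace inner product. So $D$ is spanned by joint eigenvectors. A nonzero matrix $W$ is a joint eigenvector with eigenvalue $\eta\in\Qh$ exactly when
\[
\pi_z(h)W=W\pi_z(\gamma_\eta(h))\quad\text{for all }h\in H.
\]
By Schur's lemma and Lemma~\ref{lem:torus}, this happens exactly when $\eta\in\Lambda^\perp$ and $W$ is a multiple of $W_\eta$. Hence $\{W_\eta:\eta\in\Lambda^\perp\}$ is a basis for $D$.

So $D$ has dimension $n$, and it is commutative by Lemma~\ref{lem:commute}. Therefore $\pi_z|_N$ is a sum of $n$ inequivalent irreducible representations, each necessarily one-dimensional. They correspond to the minimal projections of $D$. The group $Q$ permutes these transitively because $\pi_z$ is irreducible. An element $q$ acts trivially on $D$ if and only if $\eta(q)=1$ for all $\eta\in\Lambda^\perp$, that is, if and only if $q\in\Lambda$. Since $Q$ is abelian, $\Lambda$ is the stabiliser of each minimal projection.

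Finally, each $\gamma_\chi$ fixes $N$ pointwise. So the transitivity in Lemma~\ref{lem:torus} shows that $O'$ is independent of $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:restrict}, every $\pi_{O,z}$ is trivial on $[N,N]$. So $N$ is abelian by Lemma~\ref{lem:irreps}\eqref{it:irr2}. Theorem~\ref{thm:fg} and Lemma~\ref{lem:phi} show that $N$ is the normal closure in $H$ of a finite set, and this is \eqref{it:m1}.

For \eqref{it:m2}, let $Y\subseteq\widehat N$ be the union of the orbits $O'$. By Lemma~\ref{lem:irreps}\eqref{it:irr1}, $Y$ consists of the characters of $N$ that occur in some finite-dimensional unitary representation of $H$. We claim that $O\mapsto O'$ is injective. Suppose that $O'=P'$, and put $\pi=\pi_{O,z}$ and $\sigma=\pi_{P,y}$ for some $z$ and $y$. The space of $N$-equivariant maps from $\pi$ to $\sigma$ is nonzero, and $Q$ acts on it by $W\mapsto\sigma(h)W\pi(h)^*$. A joint eigenvector intertwines $\pi\circ\gamma_\chi$ with $\sigma$ for some $\chi$. So $P=O$ by Lemma~\ref{lem:torus}, as claimed. Since $O$ and $O'$ have the same stabiliser, we deduce that
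\begin{equation}\label{eq:count}
|Y\cap\widehat{N_\Lambda}|=|X^\Lambda|<\infty
\end{equation}
for each $\Lambda$ of finite index.

By \eqref{it:m1}, $N_\Lambda$ is a finitely generated abelian group. Let $\kappa$ be a character of $N_\Lambda$ of finite order, and let $N_1\subseteq N$ be the intersection of the kernels of its finitely many $Q$-translates. Then $N_1$ is normal in $H$ and has finite index in $N$. The group $H/N_1$ is polycyclic, and hence residually finite. So $N/N_1$ embeds in a finite quotient of $H/N_1$, and $\kappa$ occurs in the regular representation of that quotient. Thus $\kappa\in Y$. By \eqref{eq:count}, $N_\Lambda$ has only finitely many characters of finite order, and so it is finite. All its characters therefore lie in $Y$, and \eqref{eq:count} gives \eqref{it:m2}.

Taking $\Lambda=Q$ shows that $N/[N,H]$ has order $|X^Q|$. By Lemma~\ref{lem:phi}, so does its quotient $N/[H,H]$. This proves \eqref{it:m3}.
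\end{proof}

\section{Actions with constant winding}\label{sec:winding}

We now supply actions to which Theorem~\ref{thm:main} applies. Our tool is the Pimsner--Voiculescu sequence \cite{PV}, which is natural for equivariant homomorphisms. The $K_1$-computation in part~\eqref{it:w2} is a special case of results in \cite{FPV, Li}; we include the short argument.

\begin{prop}\label{prop:winding}
The following actions have constant winding:
\begin{enumerate}
\item\label{it:w1} an action of $\Z$ on $X$ that has a finite orbit, and for which every continuous invariant function $X\to\Z$ is constant;
\item\label{it:w2} the shift action of $Q$ on $X=E^Q$, for a nonempty finite set $E$.
\end{enumerate}
\end{prop}
\begin{proof}
\eqref{it:w1} Let $\partial:K_1(\Aa)\to K_0(C(X))$ be the boundary map, with its sign chosen so that $\partial[u_1]=[1]$. Let $u\in\Aa$ be unitary. The class $\partial[u]$ is invariant under $\Z$, and so its rank is a continuous invariant function $X\to\Z$. Call its constant value $k$. Then $\partial[uu_{-k}]$ has rank zero at every point.

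Let $O$ be a finite orbit. The image of $\partial[uu_{-k}]$ in $K_0(C(O))$ is zero. The boundary map for $C(O)\rtimes\Z$ is injective because $K_1(C(O))=0$. By naturality, $uu_{-k}$ has class zero in $K_1(C(O)\rtimes\Z)$. So $w_O(u)=w_O(u_k)=|O|k$ by \eqref{eq:wq}.

\eqref{it:w2} Fix an element $0\in E$, write $x_0$ for the constant configuration $0$, and put $U=X\setminus\{x_0\}$. Then $K_1(C_0(U))=0$, and $K_0(C_0(U))$ is the group of locally constant functions $X\to\Z$ that vanish at $x_0$. The functions $1$ and $1_{\{c\}}$, for $c\ne0$, form a basis for $C(E,\Z)$. Taking tensor products shows that $K_0(C_0(U))$ has a basis consisting of the indicator functions of the sets
\[
\{x:x_q=c_q\text{ for all }q\in S\},
\]
where $S\subseteq Q$ is finite and nonempty and each $c_q\in E\setminus\{0\}$. Since $Q$ is torsion-free, it permutes this basis freely. So $K_0(C_0(U))$ is a free module over $\Z[Q]=\Z[t_1^{\pm1},\dots,t_d^{\pm1}]$.

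Let $B_j=C_0(U)\rtimes\Z^j$. Suppose that $j<d$, that $K_1(B_j)=0$, and that $K_0(B_j)$ is free over $\Z[t_{j+1}^{\pm1},\dots,t_d^{\pm1}]$. The Pimsner--Voiculescu sequence identifies $K_1(B_{j+1})$ and $K_0(B_{j+1})$ with the kernel and cokernel of $1-t_{j+1}$ on $K_0(B_j)$. The kernel is zero, and the cokernel is free over the ring in the remaining variables. By induction, $K_1(I_U)=K_1(B_d)=0$.

It follows that the quotient map $\varepsilon:\Aa\to\Aa/I_U=C^*(Q)$ is injective on $K_1$. Let $u\in\Aa$ be unitary. The unitary $\varepsilon(u)\in C(\Qh)$ is homotopic to $\varepsilon(u_q)$ for some $q\in Q$. Hence $[u]=[u_q]$ in $K_1(\Aa)$, and $w_O(u)=|O|q$ for every $O$.
\end{proof}

\section{Lamplighter groups and abelian-by-cyclic groups}\label{sec:apps}

Theorem~\ref{thm:main} reduces $C^*$-superrigidity to the problem of recognising a module from the orders of its coinvariants. We solve that problem in two settings. The first is that of the lamplighter groups $F\wr Q=F^{(Q)}\rtimes Q$, which are amenable and icc for every nontrivial finite abelian group $F$.

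\begin{thm}\label{thm:lamp}
Let $F$ be a nontrivial finite abelian group and let $d\ge1$. Then $F\wr\Z^d$ is $C^*$-superrigid if and only if $|F|$ is squarefree.
\end{thm}

For the second setting we need some notation. Let $R=\Z[t^{\pm1}]$. This is a two-dimensional unique factorisation domain, so each nonzero prime ideal is either principal or maximal. For $f\in R$ put $f^*(t)=f(t^{-1})$. A finitely generated torsion $R$-module $B$ has a finite filtration with factors $R/P_i$, where the $P_i$ are nonzero primes. We define $\Delta_B$ to be the product of generators of those $P_i$ that are principal. The exponent in $\Delta_B$ of an irreducible element $g$ is the length of the localisation $B_{(g)}$. So $\Delta_B$ is well defined up to a unit $\pm t^k$, and $\Delta_B\Delta_B^*$ is well defined.

\begin{thm}\label{thm:cyclic}
Let $A$ be a nonzero finitely generated torsion $R$-module with no nonzero finite submodule, and suppose that $\Delta_A$ has no zero on the unit circle. Then $G=A\rtimes\Z$ is amenable and icc. Let $H$ be a discrete group with $C^*(H)\cong C^*(G)$.
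\begin{enumerate}
\item\label{it:c1} We have $H\cong B\rtimes\Z$, where $B$ is a finitely generated torsion $R$-module with no nonzero finite submodule, and $\Delta_B\Delta_B^*=\Delta_A\Delta_A^*$.
\item\label{it:c2} If $\Delta_A=f$ is irreducible, then $H\cong\mathfrak b\rtimes\Z$ for a nonzero ideal $\mathfrak b$ of $R/(f)$.
\end{enumerate}
\end{thm}

A nonzero principal ideal of $R/(f)$ is isomorphic to $R/(f)$ as a module, so Theorem~\ref{thm:cyclic} has the following consequence.

\begin{cor}\label{cor:pid}
Let $f\in R$ be irreducible with no zero on the unit circle, and suppose that $R/(f)$ is a principal ideal domain. Then $(R/(f))\rtimes\Z$ is an amenable icc group that is $C^*$-superrigid.
\end{cor}

We begin with the algebra behind Theorem~\ref{thm:lamp}.

\begin{lemma}\label{lem:free}
Let $m$ be squarefree, and let $N$ be a finitely generated $\Z[Q]$-module such that $|N_{kQ}|=m^{k^d}$ for all $k\ge1$. Then $N\cong(\Z/m\Z)[Q]$.
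\end{lemma}
\begin{proof}
Every finite quotient module of $N$ is a quotient of some $N_{kQ}$. So the primes dividing its order all divide $m$.

Suppose that $N$ is not a torsion group. Then its support contains a prime ideal $P$ with $P\cap\Z=0$. The ring $\Z[Q]/P$ is a finitely generated domain of characteristic zero. By the Nullstellensatz it maps onto a finitely generated subring of a number field, so only finitely many rational primes are invertible in it. Choose a prime $\ell\nmid m$ and a maximal ideal $\mathfrak m\supseteq P+\ell\Z[Q]$. By Nakayama's lemma, $N/\mathfrak mN$ is a nonzero finite $\ell$-group, which is impossible.

So $N$ is a torsion group, and it has finite exponent because it is a finitely generated module. Its $p$-primary part is zero for $p\nmid m$, since that part has no nonzero finite quotient. Treating the other primary parts separately, we may assume that $m=p$ is prime and that $p^eN=0$ for some $e$.

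Let $S=\F_p[Q]$ and $M=N/pN$, and let $r$ be the rank of $M$ over the domain $S$. For $\zeta\in(\overline\F_p^{\,\times})^d$, let $r(\zeta)\geq r$ be the dimension of the fibre of $M$ at $\zeta$. If $p\nmid k$, then $\overline\F_p[Q/kQ]$ is semisimple, and so
\begin{equation}\label{eq:fibres}
\dim_{\F_p}M_{kQ}=\sum_{\zeta\in\mu_k^d}r(\zeta),
\end{equation}
where $\mu_k$ is the group of $k$th roots of unity in $\overline\F_p$.

Suppose that $r=0$. Then $M$ is annihilated by a nonzero $g\in S$, and $g$ has $O(k^{d-1})$ zeros in $\mu_k^d$. The function $r(\zeta)$ is bounded and vanishes off these zeros, so the sum in \eqref{eq:fibres} is $O(k^{d-1})$. Each $p^iN/p^{i+1}N$ is a quotient of $M$. Hence $k^d=\log_p|N_{kQ}|\le e\dim M_{kQ}=O(k^{d-1})$ for $p\nmid k$, a contradiction.

So $r\ge1$. The left-hand side of \eqref{eq:fibres} is at most $k^d$, and every $\zeta$ lies in some $\mu_k^d$ with $p\nmid k$. Therefore $r(\zeta)=r=1$ for all $\zeta$. So each localisation of $M$ at a maximal ideal is cyclic of rank one, and hence free. Thus $M$ is invertible, and $M\cong S$ because $S$ is a unique factorisation domain.

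Now $|M_{kQ}|=p^{k^d}=|N_{kQ}|$ for every $k\ge1$. So $pN$ has zero image in every $N_{kQ}$, and hence in every finite quotient of $N$. It follows that $pN=0$ and $N\cong S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lamp}]
Put $m=|F|$. We have $C^*(F\wr Q)\cong C(X)\rtimes Q$, where $X=\widehat F^{\,Q}$ is the full shift on $m$ symbols. If $m$ is not squarefree, choose an abelian group $F'\not\cong F$ of order $m$. Then $F'\wr Q$ has the same $C^*$-algebra as $F\wr Q$, and a different abelianisation.

Suppose that $m$ is squarefree, so that $F\cong\Z/m\Z$, and let $C^*(H)\cong C^*(F\wr Q)$. The shift is expansive and its finite orbits are dense. It has constant winding by Proposition~\ref{prop:winding}, and $|X^{kQ}|=m^{k^d}$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:free}, $H$ is an extension of $Q$ by $N\cong(\Z/m\Z)[Q]$. We just have to see that this extension splits.

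The groups $H^j(Q,N)$ are the cohomology groups of the Koszul complex of $t_1-1,\dots,t_d-1$ on $N$. This sequence is regular on $N$, so $H^j(Q,N)=0$ for $j\ne d$. Hence the extension splits if $d\ne2$.

Let $d=2$, and let $s_1,s_2\in H$ lift the generators of $Q$. Writing $N$ additively, Theorem~\ref{thm:main}\eqref{it:m3} gives
\[
[s_1,s_2]\in[N,H]=(t_1-1)N+(t_2-1)N.
\]
For $a_1,a_2\in N$ we have
\[
[a_1s_1,a_2s_2]=[s_1,s_2]+(1-t_2)a_1+(t_1-1)a_2.
\]
So we can choose commuting lifts, and again $H\cong F\wr Q$.
\end{proof}

Theorem~\ref{thm:cyclic} rests on two further lemmas, neither of which is essentially new. The first is the module-theoretic form of Fox's formula for the homology of cyclic branched covers. The second is a variant of the results of Fried \cite{Fried} and Hillar \cite{Hillar} on cyclic resultants.

\begin{lemma}\label{lem:fox}
Let $B$ be a finitely generated $R$-module with no nonzero finite submodule. Then $B/(t^n-1)B$ is finite for all $n\ge1$ if and only if $B$ is a torsion module and $\Delta_B$ vanishes at no root of unity. In that case $t^n-1$ is injective on $B$, and
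\[
|B/(t^n-1)B|=\prod_{\zeta^n=1}|\Delta_B(\zeta)|.
\]
\end{lemma}
\begin{proof}
Take a filtration of $B$ with factors $R/P_i$, where the $P_i$ are prime. The support of $B/(t^n-1)B$ is the union of the supports of the modules $R/(P_i,t^n-1)$. So the former is finite if and only if all the latter are. This fails if some $P_i=0$. If $P_i=(g)$ with $g\neq0$, then $R/(g,t^n-1)$ is the cokernel of multiplication by $g$ on $\Z[t]/(t^n-1)$, which has determinant $\prod_{\zeta^n=1}g(\zeta)$. The stated equivalence follows.

Suppose that the equivalent conditions hold, and consider multiplication by $t^n-1$ on each factor. On a factor $R/(g)$ it is injective, with cokernel of order $\prod_{\zeta^n=1}|g(\zeta)|$. On a finite factor, its kernel and cokernel have the same order. By the snake lemma, its kernel and cokernel on $B$ are finite, and the ratio of their orders is multiplicative along the filtration. The kernel on $B$ is a finite submodule, so it is zero. This gives the formula.
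\end{proof}

\begin{lemma}\label{lem:resultants}
Suppose that $f,g\in R$ vanish at no root of unity, and that $\prod_{\zeta^n=1}|f(\zeta)|=\prod_{\zeta^n=1}|g(\zeta)|$ for all $n\ge1$. Then $ff^*=gg^*$.
\end{lemma}
\begin{proof}
Up to powers of $t$, write $f=a\prod_i(t-\lambda_i)$ and $g=b\prod_j(t-\mu_j)$ with all $\lambda_i,\mu_j\in\C^\times$. The product $\prod_{\zeta^n=1}f(\zeta)$ is an integer, and it equals $\pm a^n\prod_i(1-\lambda_i^n)$. So the hypothesis gives
\[
a^{2n}\prod_i(1-\lambda_i^n)^2=b^{2n}\prod_j(1-\mu_j^n)^2\quad\text{for all }n\ge1.
\]
Let $\Gamma\le\C^\times$ be generated by $a$, $b$ and the $\lambda_i$ and $\mu_j$. Write $[\lambda]$ for the element of the group ring $\Z\Gamma$ corresponding to $\lambda\in\Gamma$. The sequences $(\lambda^n)_{n\ge1}$, for $\lambda\in\Gamma$, are linearly independent. Hence
\[
[a^2]\prod_i(1-[\lambda_i])^2=[b^2]\prod_j(1-[\mu_j])^2.
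\]

The $\lambda_i$ and $\mu_j$ have infinite order, so there is a homomorphism $v:\Gamma\to\Z$ that is nonzero on each of them. Choose $\lambda_i'\in\{\lambda_i^{\pm1}\}$ and $\mu_j'\in\{\mu_j^{\pm1}\}$ on which $v$ is positive. Since $(1-[\lambda])^2=[\lambda^2](1-[\lambda^{-1}])^2$, there exist $c,c'\in\Gamma$ with
\[
[c]\prod_i(1-[\lambda_i'])^2=[c']\prod_j(1-[\mu_j'])^2.
\]
Grade $\Z\Gamma$ by $v$. Comparing components of lowest degree gives $c=c'$, and we cancel $[c]$. Unless both products are empty, let $k$ be the least value of $v$ on the $\lambda_i'$ and $\mu_j'$. Comparing components of degree $k$ gives
\[
\sum_{v(\lambda_i')=k}[\lambda_i']=\sum_{v(\mu_j')=k}[\mu_j'],
\]
so some $\lambda_i'$ equals some $\mu_j'$. The element $1-[\lambda_i']$ is not a zero divisor, because its lowest component is $1$. So we can cancel its square. By induction, the $\lambda_i'$ and the $\mu_j'$ agree as multisets.

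Thus $ff^*$ and $gg^*$ have the same zeros in $\C^\times$, with multiplicities, and their ratio is a scalar multiple of a power of $t$. Both are invariant under $t\mapsto t^{-1}$, so the ratio is constant. The case $n=1$ of the hypothesis shows that it is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
The group $G$ is metabelian, and hence amenable. The module $A$ is infinite, and by Lemma~\ref{lem:fox} each $t^n-1$ with $n\ne0$ is injective on it. So every nonzero element of $A$ has infinite orbit, and every element of $G\setminus A$ has infinitely many conjugates under $A$. Thus $G$ is icc.

Let $X=\widehat A$, in which the finite orbits are dense. The dual of a finitely generated $R$-module is expansive if and only if no associated prime has a common zero on the unit circle \cite[Theorem~6.5]{Schmidt}. The associated primes of $A$ are generated by irreducible factors of $\Delta_A$, because $A$ has no nonzero finite submodule. So the action on $X$ is expansive. The Fourier coefficients of a continuous invariant function on $X$ are square-summable and constant on orbits in $A$, so such a function is constant. By Proposition~\ref{prop:winding}, the action has constant winding.

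\eqref{it:c1} Theorem~\ref{thm:main} shows that $H\cong B\rtimes\Z$ for a finitely generated $R$-module $B$ with
\[
|B/(t^n-1)B|=|X^{n\Z}|=|A/(t^n-1)A|\quad\text{for all }n\ge1.
\]
Since $G$ is amenable and icc, $C^*(G)$ has trivial centre. The sum of the elements of a nonzero finite submodule of $B$ would be a nonscalar central element of $C^*(H)$, so there is no such submodule. Lemmas~\ref{lem:fox} and~\ref{lem:resultants} now give \eqref{it:c1}.

\eqref{it:c2} By unique factorisation, $\Delta_B\Delta_B^*=ff^*$ forces $\Delta_B$ to be $f$ or $f^*$, up to a unit. Replacing the generator of $\Z$ by its inverse if necessary, we may assume that $\Delta_B=f$. Then $(f)$ is the only associated prime of $B$, so $B$ embeds in $B_{(f)}$. This localisation has length one, and so it is isomorphic to the field of fractions of $R/(f)$. Clearing the denominators of a finite generating set identifies $B$ with a nonzero ideal of $R/(f)$.
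\end{proof}

The lamplighter groups have torsion and are not finitely presented. We finish with two examples in which Corollary~\ref{cor:pid} produces groups that are torsion-free and finitely presented.

\begin{ex}
Let $n$ be an integer with $|n|\ge2$, and take $f=t-n$. Then $R/(f)=\Z[1/n]$ is a principal ideal domain, and
\[
\Z[1/n]\rtimes\Z\cong BS(1,n)=\langle a,s\mid sas^{-1}=a^n\rangle.
\]
So $BS(1,n)$ is $C^*$-superrigid. More generally, let $a$ and $b$ be coprime nonzero integers with $|a|\ne|b|$, and take $f=bt-a$. Then $R/(f)=\Z[1/ab]$, and the metabelian group $\Z[1/ab]\rtimes_{a/b}\Z$ is $C^*$-superrigid as well.
\end{ex}

\begin{ex}\label{ex:sol}
Let $M\in GL_2(\Z)$ have no eigenvalue on the unit circle, and let $G=\Z^2\rtimes_M\Z$. The characteristic polynomial $f$ of $M$ is irreducible, and $R/(f)$ is an order in a real quadratic field. Such an order has only finitely many isomorphism classes of ideals. So Theorem~\ref{thm:cyclic} shows that, up to isomorphism, only finitely many groups have the same $C^*$-algebra as $G$, and each is of the form $\Z^2\rtimes\Z$.

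For the cat map
\[
M=\begin{pmatrix}2&1\\1&1\end{pmatrix}
\]
we have $f=t^2-3t+1$, and $R/(f)\cong\Z[(1+\sqrt5)/2]$ is a principal ideal domain. So the corresponding lattice $G$ in $\mathrm{Sol}$ is a polycyclic icc group that is $C^*$-superrigid.
\end{ex}

\begin{rmk}
Two natural cases are left open by our argument. The numbers of periodic points do not see the ideal class in Theorem~\ref{thm:cyclic}\eqref{it:c2}, and we do not know whether the $C^*$-algebra does; so we have not shown that every group in Example~\ref{ex:sol} is $C^*$-superrigid. Also, the action associated to $\Z\wr\Z$ is not expansive, so Theorem~\ref{thm:main} says nothing about that group.
\end{rmk}

\end{document}
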